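\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Classifying isotropic actions on proper metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An isometric action is isotropic if, up to a bounded error $D$, it is transitive on pairs of points at any given distance. Osin and Oyakawa showed that this property governs the classification of group actions on hyperbolic spaces. We determine the proper geodesic spaces that admit such actions, with no assumption on curvature. Each of them lies within Gromov--Hausdorff distance $CD$ of a Euclidean space, a circle, a symmetric space of rank one, or a biregular tree, and the approximation is equivariant. For unbounded spaces, $C$ is an absolute constant. For compact spaces, it depends only on a covering number at scale $D$, and this dependence is necessary. Thus the Wang--Tits classification of two-point homogeneous spaces is stable with linear error, and trees are the only new models. We also obtain large-scale analogues of the theorems of Macpherson and Cameron on distance-transitive graphs.
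\end{abstract}

\section{Introduction}

The problem of deriving geometry from the free mobility of rigid bodies goes back to Riemann, Helmholtz and Lie. Its metric form was solved in the 1950s by Wang \cite{Wan} and Tits \cite{Tit}. They classified the connected locally compact metric spaces in which any two equidistant pairs of points are related by an isometry.

A large-scale version of this condition has recently appeared in geometric group theory.

\begin{defn}[{\cite[Definition 2.10]{OO}}]
Let $D\ge 0$. An isometric action of a group $G$ on a metric space $S$ is \emph{$D$-isotropic} if, whenever $\d_S(x,y)=\d_S(x',y')$, some $g\in G$ satisfies $\d_S(gx,x')\le D$ and $\d_S(gy,y')\le D$. It is \emph{isotropic} if this holds for some $D$. We call $S$ itself $D$-isotropic if the action of $\Isom(S)$ is.
\end{defn}

Osin and Oyakawa \cite{OO} proved that the isotropic actions are exactly the minimal ones among cobounded general type actions on hyperbolic spaces. They also showed that the general type actions of a countable group admit a smooth classification if and only if all the cobounded ones are isotropic. Their work assumes hyperbolicity and does not identify the spaces involved. This leaves the following question.

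\begin{prob}\label{prob}
Which geodesic metric spaces admit isotropic actions?
\end{prob}

We solve Problem \ref{prob} for proper spaces, the setting of Wang and Tits. The answer has two parts.

\begin{itemize}
\item {\bf Unbounded spaces.} Every unbounded, proper, geodesic, $D$-isotropic space agrees, up to an additive error of $2000D$, with a Euclidean space, a negatively curved symmetric space, or a tree. In particular, isotropy forces the space to be either hyperbolic or flat on the large scale.
\item {\bf Compact spaces.} Every compact, geodesic, $D$-isotropic space agrees, up to an additive error of $CD$, with a point, a round sphere, or a projective space. Here $C$ depends only on the number of $D$-balls needed to cover a $2D$-ball. It does not depend on the diameter.
\end{itemize}

The error in these statements is additive and does not grow with the distances being compared. Up to quasi-isometry, the first statement holds under a much weaker hypothesis: it is enough to have boundedly many types of pairs at each distance in some unbounded set. Precise statements are given in the next section.

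\section{Background and main results}

\paragraph{2.1. Model spaces.}
All actions on metric spaces are isometric, and all balls are closed. A metric space is \emph{proper} if its balls are compact. The isometry group of a proper space is locally compact and acts continuously and properly. We use the classical theorem in the following form.

\begin{thm}[Wang \cite{Wan}, Tits \cite{Tit}]\label{Thm:WT}
Up to scaling, a proper geodesic $0$-isotropic space is isometric to a point, a Euclidean space $\EE^n$, a circle, or a Riemannian symmetric space of rank one of compact or non-compact type.
\end{thm}

\begin{defn}
A \emph{model space} is a space listed in Theorem \ref{Thm:WT}, with any scaling, or a \emph{thick tree}. The latter means a biregular tree with finite valencies at least $3$ and edges of equal length. An action on a model space $M$ is \emph{standard} if the following hold.
\begin{enumerate}
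\item[(a)] If $M$ is a manifold of dimension at least $2$, the action is $0$-isotropic.
\item[(b)] If $M$ is a thick tree, the stabilizer of each vertex is transitive on the non-backtracking paths of any given length that start at this vertex.
\end{enumerate}
\end{defn}

In case (a), a closed subgroup of $\Isom(M)$ acts in a standard way if and only if it is transitive on unit tangent vectors. Its identity component then has the same property, and the identity component of each point stabilizer is transitive on the unit tangent sphere.

\paragraph{2.2. The classification theorem.}
Suppose that $G$ acts on metric spaces $S$ and $M$. A map $F\colon S\to M$ is a \emph{$C$-rough conjugacy} if $F(S)$ is $C$-dense in $M$ and
$$
|\d_M(F(x),F(y))-\d_S(x,y)|\le C,\qquad \d_M(F(gx),gF(x))\le C
$$
for all $x,y\in S$ and $g\in G$. The Gromov--Hausdorff distance between $S$ and $M$ is then at most $2C$. Our main result is the following.

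\begin{thm}\label{Thm:main}
Let $S$ be a proper, geodesic, $D$-isotropic space, where $D>0$. Then there exist a standard action of $\Isom(S)$ on a model space $M$ and a $CD$-rough conjugacy $S\to M$, where $C$ is as follows.
\begin{enumerate}
\item[(a)] If $S$ is unbounded, one can take $C=2000$.
\item[(b)] If $S$ is compact and every ball of radius $2D$ in $S$ is covered by $N$ balls of radius $D$, then $C$ depends only on $N$.
\end{enumerate}
\end{thm}

By restriction, the theorem applies to every isotropic action of an abstract group on a proper geodesic space.

\begin{cor}\label{Cor:dich}
A proper geodesic space with an isotropic action is either Gromov hyperbolic or at finite Gromov--Hausdorff distance from $\EE^n$ for some $n\ge 2$.
\end{cor}

\paragraph{2.3. Counting directions.}
Given an action of $G$ on $S$, let $\nu_D(r)$ be the least cardinality of a set of pairs of points such that every pair at distance $r$ can be moved by an element of $G$ to within $D$ of one of them. For a $D$-isotropic action, $\nu_D(r)\le 1$ for all $r$.

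\begin{thm}\label{Thm:dir}
Let $G$ act coboundedly on an unbounded proper geodesic space $S$. Suppose that $\liminf_{r\to\infty}\nu_D(r)<\infty$ for some $D$. Then the closure of the image of $G$ in $\Isom(S)$ has a standard action on a model space $M$, and there is a coarsely equivariant quasi-isometry $S\to M$.
\end{thm}

\paragraph{2.4. An application to graphs.}
Macpherson \cite{Mac} proved that an infinite, locally finite, distance-transitive graph consists of complete graphs glued in a tree-like pattern. Cameron \cite{Cam} proved that there are only finitely many finite distance-transitive graphs of any given valency greater than $2$. Both results have large-scale analogues.

\begin{cor}\label{Cor:graphs}
\begin{enumerate}
\item[(a)] Let $X$ be an infinite, connected, locally finite, vertex-transitive graph. Suppose that the stabilizer of a vertex $v$ has at most $k$ orbits on the sphere of radius $r$ about $v$ for infinitely many $r$. Then $X$ is quasi-isometric to a tree.
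\item[(b)] For all $k\in\NN$ and $D>0$, there is $C$ such that every finite, connected, $D$-isotropic graph with valencies at most $k$ is within Gromov--Hausdorff distance $C$ of a point or a circle.
\end{enumerate}
\end{cor}

\paragraph{2.5. Examples.}
The linear dependence on $D$ in Theorem \ref{Thm:main} is optimal, as one sees by rescaling the strip $\RR\times[0,1]$. Properness cannot be dropped, since the infinite-dimensional Hilbert space and the Urysohn space are $0$-isotropic. The covering number in part (b) is also needed.

\begin{ex}
The $1$-skeleton of the $n$-dimensional cube is $3$-isotropic. It contains an isometric tripod with legs of length $\lfloor n/3\rfloor$. Compact model spaces have non-negative curvature, so the three comparison angles at one point of any quadruple add up to at most $2\pi$. For the tripod, the sum is $3\pi$. Hence the distance from this graph to the class of model spaces grows linearly in $n$.
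\end{ex}

\paragraph{2.6. Earlier work.}
For general type actions on proper spaces already known to be hyperbolic, the quasi-isometric form of Theorem \ref{Thm:main}(a) can be deduced from work of Hamenst\"adt \cite{Ham} and Caprace--Cornulier--Monod--Tessera \cite[Theorem 8.1]{CCMT}, together with \cite{OO}. The new points here are the removal of the curvature assumption, the uniform additive bounds, the compact case, and Theorem \ref{Thm:dir}. In other directions, Gelander \cite{Gel} described the limits of finite homogeneous spaces, and Lebedeva and Petrunin \cite{LP} classified the length spaces in which all partial isometries extend.

Several ideas in the proofs come from elsewhere. The totally disconnected case uses tidy subgroups, due to Willis \cite{Wil}, and the tree that Baumgartner and Willis \cite{BW} attach to them. Our pigeonhole argument for Busemann functions is close to that of Tointon and Yadin \cite{TY}. The circumradius estimate in Lemma \ref{Lem:base} is adapted from Breuillard and Fujiwara \cite{BF}. Lemma \ref{Lem:model} is a version of Hrushovski's model theorem \cite{Hru}, proved by almost periodicity of convolutions (cf.\ \cite{CS}). Correcting approximate actions in the manner of Kazhdan \cite{Kaz} is a familiar device; see \cite{Ben} for a recent use.

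The compact case also relies on theorems of Breuillard--Green--Tao and van Bon--Stellmacher, stated in Section 5. The latter uses the classification of finite simple groups. Our proof gives no explicit value of $C$ in Theorem \ref{Thm:main}(b).

\paragraph{2.7. Structure of the paper.}
Section 3 classifies locally compact groups with boundedly many directions. Section 4 turns an action on a model space into a rough conjugacy with an absolute constant. Section 5 constructs such actions for compact spaces of large diameter. The main results are deduced in Section 6.

\section{Locally compact groups with few directions}

\paragraph{3.1. A pigeonhole principle.}
A \emph{pseudo-length} on a group $G$ is a symmetric subadditive function $\ell\colon G\to[0,\infty)$ with $\ell(1)=0$. If $W\lhd G$, then $\bar\ell(g)=\inf\ell(Wg)$ is a pseudo-length on $G/W$, and $\bar\ell\le\ell\le\bar\ell+\sup\ell(W)$.

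\begin{defn}\label{Def:few}
A compactly generated, non-compact, locally compact group $G$ has \emph{few directions} if there exist a pseudo-length $\ell$ on $G$ and an unbounded set $\mathcal R\subseteq[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] A subset of $G$ is $\ell$-bounded if and only if it is relatively compact.
\item[(b)] For every $t\ge0$, there are $k\in\NN$ and a compact set $Q$ such that each shell $\{g\mid r\le\ell(g)\le r+t\}$, $r\in\mathcal R$, is covered by $k$ sets of the form $QgQ$.
\end{enumerate}
\end{defn}

Using $\bar\ell$, one sees that this property passes to quotients by compact normal subgroups. The goal of this section is the following.

\begin{thm}\label{Thm:LC}
A group with few directions has a continuous, proper, cocompact, standard action on an unbounded model space.
\end{thm}

Fix $G$ and $\ell$ as in Definition \ref{Def:few}. A sequence $(y_n)$ in $G$ is a \emph{$t$-path} if $\ell(y_n)$ is unbounded and $|\ell(y_{n+1})-\ell(y_n)|\le t$ for all $n$. Two sequences $(y_n)$ and $(z_n)$ \emph{meet modulo} a set $Q$ if $y_n\in Qz_{n'}Q$ for a sequence of pairs $(n,n')$ with $n,n'\to\infty$.

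\begin{lem}\label{Lem:pig}
For every $t$, there are $k\in\NN$ and a compact symmetric set $Q$ such that, among any $k+1$ $t$-paths, two meet modulo $Q$. If $V$ is a compact open subgroup of $G$, one can take $Q=V$.
\end{lem}

\begin{proof}
A $t$-path visits every shell of width $t$ and sufficiently large radius. So for each large $r\in\mathcal R$, two of the paths visit the same member of the covering inside this shell. The same two paths occur for an unbounded set of $r$. After enlarging $Q$, this proves the first claim. For the second, cover the set $Q$ from Definition \ref{Def:few} by finitely many left cosets of $V$, and also by finitely many right cosets. Each shell is then covered by boundedly many double cosets of $V$.
\end{proof}

\begin{lem}\label{Lem:normal}
Every closed, compactly generated, normal subgroup $A$ of $G$ is compact or cocompact.
\end{lem}

\begin{proof}
If $A$ is not compact, it contains an unbounded sequence $(z_n)$ such that all $z_n^{-1}z_{n+1}$ lie in a compact set. The sequences $(xz_n)$, $x\in G$, are then $t$-paths for a single $t$. Let $k$ and $Q$ be given by Lemma \ref{Lem:pig}. If $G/A$ is not compact, we can choose $x_0,\dots,x_k$ with $x_j\notin Qx_iQA$ for $i<j$. No two of the paths $(x_jz_n)$ meet modulo $Q$, a contradiction.
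\end{proof}

In particular, the identity component $G^\circ$ is cocompact or compact. We treat the two cases in turn.

\paragraph{3.2. Almost connected groups.}
\begin{proof}[Proof of Theorem \ref{Thm:LC} when $G^\circ$ is cocompact]
By the solution of Hilbert's fifth problem \cite{MZ55}, we may factor out the maximal compact normal subgroup. So assume that $G$ is a Lie group with finitely many components and no non-trivial compact normal subgroups.

Suppose that the radical of $G^\circ$ is non-trivial. Then $G$ has a non-trivial closed connected abelian normal subgroup $A$. Its maximal torus is normal in $G$, so $A\cong\RR^n$. By Lemma \ref{Lem:normal}, $A$ is cocompact. An extension of a compact group by a normal vector subgroup splits. Hence $G$ acts properly on $M=\EE^n$, with $A$ acting as the group of all translations.

Otherwise, $G^\circ$ is semisimple. Its center is finitely generated, and it is not cocompact by Weyl's theorem. By Lemma \ref{Lem:normal}, the center is finite and hence trivial. There are no compact factors either. Thus $G$ acts properly on the symmetric space $M$ of $G^\circ$.

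In both cases, $M$ is a symmetric space of non-positive curvature and $G$ contains all transvections. Fix $p\in M$. For a point $\xi$ of the visual boundary, let $\tau_\xi$ be the transvection that moves $p$ a unit distance towards $\xi$. The sequences $(\tau_\xi^n)$ are $t$-paths for a single $t$. If $(\tau_\xi^n)$ and $(\tau_\zeta^n)$ meet modulo a compact set $Q$, then passing to the limit gives $\xi\in Q\zeta$. So $G$ has finitely many orbits in $\partial M$ by Lemma \ref{Lem:pig}.

Stabilizers of boundary points are transitive on $M$. Therefore these orbits coincide with the orbits of the compact group $G_p$, and they are closed. If $\dim M\ge2$, then $\partial M$ is connected, so $G_p$ is transitive on it. The action is then $0$-isotropic, and $M$ is Euclidean or has rank one.
\end{proof}

\paragraph{3.3. Totally disconnected groups.}
We need three known results. In the first two, $G$ is totally disconnected and locally compact.
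\begin{enumerate}
\item[({\bf T}$_1$)] (Willis \cite{Wil}.) For every $a\in G$, there is a compact open subgroup $V$ with the following properties. If $V_\pm=\bigcap_{n\ge0}a^{\pm n}Va^{\mp n}$, then $V=V_-V_+$, and the increasing union $V_{--}=\bigcup_{n\ge0}a^{-n}V_-a^n$ is closed.
\item[({\bf T}$_2$)] (Kr\"on--M\"oller \cite{KM}.) If $G$ is compactly generated and quasi-isometric to a tree, then it acts continuously, properly and cocompactly on a locally finite tree.
\item[({\bf T}$_3$)] (Burger--Mozes \cite[Lemma 3.1.1]{BM}.) Let $T$ be a locally finite tree with all valencies at least $3$. If a closed non-compact subgroup of $\operatorname{Aut}(T)$ is transitive on $\partial T$, then $T$ is biregular and the action is standard.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Thm:LC} when $G^\circ$ is compact]
We may assume that $G$ is totally disconnected.

\emph{Step 1: some cyclic subgroup is unbounded.} Let $U$ be a compact open subgroup. Since $G$ is compactly generated, $G/U$ is the vertex set of a connected, locally finite, $G$-invariant graph. Choose a geodesic ray $\gamma(n)=g_nU$ in it, and let
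$$b(x)=\lim_{n\to\infty}\big(\d(x,\gamma(n))-n\big)$$
be its Busemann function. The sequences $(g_j^{-1}g_{j+n})_n$, $j\ge0$, are $t$-paths for a single $t$. By Lemma \ref{Lem:pig}, two of them, with indices $i<j$, meet modulo $U$.

The $n$-th term of each sequence moves the vertex $U$ by exactly $n$, so the meetings have $n=n'$. Thus, for infinitely many $n$, some $h_n\in g_jUg_i^{-1}$ sends $\gamma(i+n)$ to $\gamma(j+n)$. Let $a$ be an accumulation point of these $h_n$. For each vertex $x$, we have $h_nx=ax$ for infinitely many $n$. Hence $b(ax)=b(x)+i-j$. It follows that the powers of $a$ leave every compact set.

\emph{Step 2: a subgroup acting on a tree.} Apply ({\bf T}$_1$) to $a$, and let $P=V_{--}\langle a\rangle$. An element of $V_{--}a^s$ with $s>0$ is conjugate to an element $g\in V_-a^s$. Since $aV_-a^{-1}\subseteq V_-$, we have $g^n\in V_-a^{sn}$, so $g$ lies in no compact subgroup. Consequently, $P\cap V=V_{--}\cap V$. This group is compact, so $P$ is closed in $G$ and $V_{--}$ is open in $P$. By the Baire category theorem, $V_-$ is open in $V_{--}$. Thus $P$ is an ascending HNN-extension of its compact open subgroup $V_-$. It acts properly and cocompactly on its Bass--Serre tree.

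\emph{Step 3: $P$ is cocompact.} The compact groups $a^{-n}V_+a^n$ decrease to $V_0=V_+\cap V_-$. Given $x\in G$, they are eventually contained in the open set $V_0xVx^{-1}$. So for all large $n$,
\begin{equation}\label{Eq:dc}
Va^nxV=V_-a^n(a^{-n}V_+a^n)xV\subseteq V_-a^nV_0xV\subseteq PxV.
\end{equation}
Each sequence $(a^nx)$ is an $\ell(a)$-path. If $(a^nx)$ and $(a^nx')$ meet modulo $V$, then $PxV=Px'V$ by (\ref{Eq:dc}). By Lemma \ref{Lem:pig}, the set $P\backslash G/V$ is finite. Hence $P$ is cocompact, and $G$ is quasi-isometric to a tree.

\emph{Step 4: the action is standard.} Let $T$ be the minimal invariant subtree of a tree given by ({\bf T}$_2$). If $T$ is a line, we are done. Otherwise, we suppress the vertices of valency $2$ and give all edges length $1$. Then $\partial T$ has no isolated points.

Fix a vertex $v$. For each end $\xi$, choose elements $y_n$ such that $y_nv$ is within a fixed distance of the $n$-th vertex of the ray $[v,\xi)$. These sequences are $t$-paths for a single $t$. If two of them meet modulo the compact open subgroup $G_v$, the corresponding ends lie in the same $G_v$-orbit. So $G_v$ has finitely many orbits in $\partial T$. They are closed, and hence also open. Every $G$-orbit in $\partial T$ is therefore closed and infinite. Its convex hull is an invariant subtree, so the orbit is all of $\partial T$. It remains to apply ({\bf T}$_3$).
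\end{proof}

\section{From actions on model spaces to additive estimates}

\paragraph{4.1. Pseudo-lengths of isotropic actions.}
Let $G$ act $1$-isotropically on a geodesic space $S$, and fix $o\in S$. The orbit $Go$ is $1$-dense. We write
$$\ell(g)=\d_S(o,go),\qquad B_r=\{g\in G\mid\ell(g)\le r\}.$$

\begin{lem}\label{Lem:basic}
Let $m$ be a pseudo-length on $G$ with $\sigma=\sup m(B_3)<\infty$.
\begin{enumerate}
\item[(a)] The set $B_3$ generates $G$, and $m\le\sigma(\ell+1)$.
\item[(b)] If $|\ell(g)-\ell(h)|\le t$, then $h\in B_1gB_{t+1}$. In particular, $|m(g)-m(h)|\le2\sigma$ if $t\le2$.
\item[(c)] Suppose that $\ell(g)=r>0$ and $\ell(h)=kr+s$, where $k\ge0$ is an integer and $0\le s<r$. Then
$$m(h)\le k\big(m(g)+2\sigma\big)+\sup m(B_{s+2}).$$
\end{enumerate}
\end{lem}

\begin{proof}
Cut a geodesic $[o,ho]$ into segments, and replace each cut point by a point of $Go$ at distance at most $1$ from it. This writes $h$ as a product of elements whose lengths differ from those of the segments by at most $2$. Segments of length at most $1$ give (a).

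For (b), we may assume by symmetry that $\ell(h)\le\ell(g)$. Take $y\in[o,go]$ with $\d_S(o,y)=\ell(h)$. By isotropy, some $u\in B_1$ satisfies $\d_S(uy,ho)\le1$. Then $h\in ugB_{t+1}$. Part (c) follows from (b) by cutting $[o,ho]$ into $k$ segments of length $r$ and one of length $s$.
\end{proof}

The main result of this section is the following. Throughout, $\e=10^{-6}$.

\begin{prop}\label{Prop:add}
Let $S$ be a proper, geodesic, $1$-isotropic space. Suppose that $G=\Isom(S)$ has a continuous standard action on a model space $M$, and let $p_0\in M$. Assume one of the following.
\begin{enumerate}
\item[(i)] $S$ is unbounded, and the action on $M$ is proper and cocompact.
\item[(ii)] $S$ and $M$ are compact, $R=\diam M\ge1/\e$, the orbit $Gp_0$ is $\e R$-dense, and $|\d_M(p_0,gp_0)-\ell(g)|\le\e R$ for all $g\in G$.
\end{enumerate}
Then, after rescaling $M$, there is a $C$-rough conjugacy $S\to M$. Here $C=2000$ in case (i) and $C=6000$ in case (ii).
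\end{prop}

\paragraph{4.2. Choosing a base point.}
We work under the assumptions of Proposition \ref{Prop:add}. The kernel $W$ of the action on $M$ is compact, and $G/W$ is a closed subgroup of $\Isom(M)$.

\begin{lem}\label{Lem:ker}
We have $W\subseteq B_{12}$.
\end{lem}

\begin{proof}
Let $g\in W$ have maximal length $r$, and suppose that $r>12$. Applying Lemma \ref{Lem:basic}(c) to $\bar\ell$, we obtain
$$\ell(h)-r\le\bar\ell(h)\le 6\ell(h)/r+r+2$$
for every $h\in G$. Hence $\ell\le4r+4$ on $G$. This is impossible in case (i). In case (ii), we have $r\le\e R$, while $\ell$ takes a value at least $(1-2\e)R$. This is again a contradiction.
\end{proof}

For $x\in M$, let $\sigma(x)=\sup_{g\in B_3}\d_M(x,gx)$. This function is continuous. It is positive, since $B_3$ generates $G$ and $G$ fixes no point.

\begin{lem}\label{Lem:base}
There exist $p\in M$ and a subgroup $K\le G$ such that the following hold, where $\sigma=\sigma(p)$ and $m(g)=\d_M(p,gp)$.
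\begin{enumerate}
\item[(a)] $K$ fixes $p$, is transitive on the directions at $p$, and is contained in $B_{612}$.
\item[(b)] The orbit $Gp$ is $\sigma$-dense. If $M$ is a manifold and $Gp\ne M$, then $\dim M=1$ and $Gp$ is evenly spaced, with gaps of length at most $\sigma$.
\item[(c)] In case (ii), $\sigma\le R/100$ and $|m-\ell|\le R/100$.
\end{enumerate}
\end{lem}

\begin{proof}
When $M$ is a manifold, our point will satisfy $\sigma(p)\le2\sigma(p_0)$ and $\d_M(p,p_0)\le400\sigma(p_0)$. This gives (c), because $\sigma(p_0)\le3+\e R\le4\e R$ in case (ii). We consider three cases.

\emph{Case 1: $M$ is a line or a circle.} We claim that some $u\in B_3$ acts as a reflection. Otherwise $G/W$ is an abelian group of translations. Since $g^{-1}\in B_1gB_1$, we get $g^2\in B_2W$ for all $g$. On the line, this contradicts the unboundedness of orbits. On the circle, it fails for an element acting approximately as a quarter turn.

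Let $p$ be a fixed point of $u$ nearest to $p_0$, so that $\d_M(p,p_0)\le\sigma(p_0)/2$. Let $K=W\cup uW\subseteq B_{15}$. The set $Gp$ is an orbit of a closed group of translations, and some element of $B_3$ moves $p$. This gives (b).

\emph{Case 2: $M$ is a manifold of dimension at least $2$.} Here (b) is clear. Let $p$ minimize the function $\sigma(x)+\d_M(x,p_0)/400$. Then
\begin{equation}\label{Eq:Ek}
\sigma(x)\ge\sigma/2\quad\text{whenever}\quad\d_M(x,p)\le200\sigma.
\end{equation}
Let $K$ be the preimage in $G$ of the identity component of the stabilizer of $p$ in $G/W$. It is transitive on the directions at $p$.

Suppose that $K\not\subseteq B_{612}$. The function $\bar\ell$ is continuous on the connected group $K/W$. By Lemma \ref{Lem:ker}, it takes every value in $[0,600]$ there. As $W$ is compact, $\ell$ takes all these values on $K$. Since $m$ vanishes on $K$, Lemma \ref{Lem:basic}(b) yields
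\begin{equation}\label{Eq:small}
m\le2\sigma\quad\text{on }B_{600}.
\end{equation}

Let $Z=M$ in case (i), and let $Z$ be the ball of radius $R/10$ about $p$ in case (ii). In the latter case, $M$ has injectivity radius $R$ and sectional curvature at most $\pi^2/R^2$. So in both cases $Z$ is convex, and for $y\in Z$ the function $\d_M(\cdot,y)^2$ has second derivative at least $1$ along unit speed geodesics in $Z$.

For $0\le j\le200$, put $Y_j=(B_3)^jp\subseteq Z$ and $f_j(x)=\sup_{y\in Y_j}\d_M(x,y)$. Let $c_j$ minimize $f_j$ on $Z$, and let $r_j=f_j(c_j)$. Since $p\in Y_j$, we have $\d_M(c_j,p)\le r_j\le j\sigma$. Convexity gives
$$f_j(x)^2\ge r_j^2+\tfrac12\d_M(x,c_j)^2\qquad\forall\,x\in Z.$$
Let $j<200$ and $g\in B_3$. Then $g^{-1}c_{j+1}\in Z$, and $f_j(g^{-1}c_{j+1})\le r_{j+1}$ because $gY_j\subseteq Y_{j+1}$. Hence
$$\d_M(g^{-1}c_{j+1},c_j)^2\le2(r_{j+1}^2-r_j^2).$$
Combining this with the same bound for $g=1$, we get $\sigma(c_{j+1})^2\le8(r_{j+1}^2-r_j^2)$. Summing over $j$ and using (\ref{Eq:Ek}), we find $r_{200}^2\ge200\sigma^2/32>4\sigma^2$. This contradicts (\ref{Eq:small}).

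\emph{Case 3: $M$ is a thick tree.} Scale the edges to length $1$. Let $p$ minimize $\sigma(\cdot)$ among the vertices, and let $K=G_p$. Since $G$ is edge-transitive and $\sigma\ge1$, (b) holds.

Every $x\in M$ is within $1/4$ of a vertex or the midpoint of an edge. If $\sigma(x)<1/2$, that point would be fixed by $B_3$. Thus $\sigma(x)\ge1/2$, and so $\sigma\le\sigma(x)+1\le3\sigma(x)$.

Define $f_j$, $c_j$ and $r_j$ as in Case 2, with $Z=M$ and for all $j\ge0$. In a tree, $f_j(x)=r_j+\d_M(x,c_j)$. The previous argument now gives $\sigma(c_{j+1})\le2(r_{j+1}-r_j)$, whence $r_j\ge j\sigma/6$. So some $h\in B_{3j}$ has $m(h)\ge j\sigma/6$. If $g\in K$ and $\ell(g)=r>0$, Lemma \ref{Lem:basic}(c) implies
$$j\sigma/6\le6j\sigma/r+\sup m(B_{r+2}).$$
Letting $j\to\infty$, we obtain $r\le36$.
\end{proof}

\paragraph{4.3. Comparing the two metrics.}
\begin{proof}[Proof of Proposition \ref{Prop:add}]
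Keep the notation of Lemma \ref{Lem:base}. Put $w=612$ and
$$\lambda=\sup_{g\in G}\frac{m(g)}{\ell(g)+w}.$$
By Lemma \ref{Lem:basic}(a), $0<\lambda<\infty$. By definition,
\begin{equation}\label{Eq:up}
m\le\lambda(\ell+w),\qquad\sigma\le\lambda(w+3).
\end{equation}

Let $0<\lambda'<\lambda$, and choose $a\in G$ with $m(a)>\lambda'(\ell(a)+w)$. Local geodesics in $M$ of length at most $\diam M$ are minimizing, and $K$ is transitive on the directions at $p$. So whenever $jm(a)\le\diam M$, we can successively choose $u_1,\dots,u_{j-1}\in K$ such that
$$h=au_1au_2\cdots u_{j-1}a$$
satisfies $m(h)=jm(a)$. Since $\ell(h)\le j(\ell(a)+w)$, we have $m(h)\ge\lambda'\ell(h)$. In case (i), $\ell(h)$ can be made arbitrarily large. In case (ii), the largest possible $j$ gives $m(h)>R/2$, and hence $\ell(h)\ge0.49R$.

Let $g\in G$ and $r=\ell(g)>0$. In case (ii), assume for now that $r\le0.49R$. Choose $h$ as above with $\ell(h)=kr+s$, where $k\ge1$ and $0\le s<r$. Lemma \ref{Lem:basic}(c) and (\ref{Eq:up}) give
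$$\lambda'(kr+s)\le k\big(m(g)+2\sigma\big)+\lambda(s+2+w).$$
Therefore $\lambda'r\le m(g)+2\sigma+(\lambda-\lambda')r+\lambda(w+2)$. Letting $\lambda'\to\lambda$, we obtain
\begin{equation}\label{Eq:low}
\ell(g)\le m(g)/\lambda+3w+8.
\end{equation}
This is also true if $\ell(g)=0$.

Now consider an arbitrary $g$ in case (ii). By Lemma \ref{Lem:base}(b), a geodesic $[p,gp]$ can be cut at points of $Gp$ into three segments of length at most $R/3+\sigma$. This gives $g=g_1g_2g_3$ with $m(g)=\sum m(g_i)$, and $\ell(g_i)<0.49R$ by Lemma \ref{Lem:base}(c). Applying (\ref{Eq:low}) to each factor, we get $\ell(g)\le m(g)/\lambda+9w+24$.

Divide the metric of $M$ by $\lambda$. Then $\sigma\le615$, and $|m-\ell|$ is at most $1844$ in case (i) and at most $5532$ in case (ii). For $x\in S$, choose $g_x\in G$ with $\d_S(x,g_xo)\le1$, and set $F(x)=g_xp$. This map distorts distances by at most $\sup|m-\ell|+2$. Since $g_{gx}^{-1}gg_x\in B_2$, it is equivariant up to an error of $\sigma$. Its image is $2\sigma$-dense by Lemma \ref{Lem:base}(b).
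\end{proof}

\section{Limits of compact isotropic spaces}

Fix a non-principal ultrafilter $\omega$ on $\NN$. Call a sequence $(S_i)$ of compact, geodesic, $1$-isotropic spaces \emph{admissible} if $\lim_\omega\diam S_i=\infty$ and there is $N$ such that every ball of radius $2$ in every $S_i$ is covered by $N$ balls of radius $1$.

Given such a sequence, choose $o_i\in S_i$. Let $G_i=\Isom(S_i)$, and define $\ell_i$ and $B_{i,r}$ as in Section 4.1. Since $S_i$ is geodesic, its balls of radius $r\in\NN$ are covered by $N^r$ unit balls. Hence $B_{i,r}$ is covered by $N^r$ left translates of $B_{i,2}$.

Let $\Gamma$ be the subgroup of the ultraproduct $\prod_\omega G_i$ on which $\ell=\lim_\omega\ell_i$ is finite. It acts on the ultralimit $S_\omega$ of the spaces $(S_i,o_i)$, which is an unbounded geodesic space. This action is $1$-isotropic, because two pairs in $S_i$ whose distances differ by $o(1)$ become equidistant after moving one point by $o(1)$. We write $B_r$ for the $\ell$-balls in $\Gamma$.

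\paragraph{5.1. A locally compact model.}
The space $S_\omega$ need not be proper. The next lemma allows us to apply Theorem \ref{Thm:LC} nevertheless.

\begin{lem}\label{Lem:model}
There is a homomorphism $\pi\colon\Gamma\to H$ with dense image, where $H$ has few directions, such that $X\subseteq\Gamma$ is $\ell$-bounded if and only if $\pi(X)$ is relatively compact. Moreover, $\overline{\pi(B_8)}$ is a neighborhood of the identity.
\end{lem}

\begin{proof}
Normalize the Haar measure of $G_i$ so that $A_i=B_{i,2}$ has measure $1$, and let $\varphi_i=1_{A_i}*1_{A_i}$. This function has integral $1$ and is supported in $B_{i,4}$. So $N^{-2}\le\|\varphi_i\|_2\le1$. Using left translations, define a continuous left-invariant pseudo-metric on $G_i$ by
$$\delta_i(g,h)=\|g\varphi_i-h\varphi_i\|_2.$$
If $\ell_i(g)>8$, then $\varphi_i$ and $g\varphi_i$ have disjoint supports, so $\delta_i(1,g)\ge N^{-2}$.

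For $r\in\NN$, the operator $L^2(B_{i,r+2})\to L^2(G_i)$, $u\mapsto u*1_{A_i}$, has squared Hilbert--Schmidt norm at most $N^{r+2}$. For $\theta>0$, at most $4N^{r+2}/\theta^2$ of its singular values exceed $\theta/2$. Hence the image of the unit ball has a $\theta$-net whose size is bounded in terms of $N$, $r$ and $\theta$. This image contains $g\varphi_i=1_{gA_i}*1_{A_i}$ for all $g\in B_{i,r}$. It follows that every $B_r$ is totally bounded in the pseudo-metric $\delta=\lim_\omega\delta_i$.

Let $Z$ be the metric completion of $(\Gamma,\delta)$, and let $\pi\colon\Gamma\to\Isom(Z)$ be given by left multiplication. Let $H$ be the closure of $\pi(\Gamma)$ in the topology of pointwise convergence. Each $\pi(B_r)$ is symmetric and has totally bounded orbits, so it is relatively compact by the Arzel\`a--Ascoli theorem. The set
$$O=\{h\in H\mid\delta(h1,1)<N^{-2}\}$$
is open, and $\pi^{-1}(O)\subseteq B_8$. Thus $O\subseteq\overline{\pi(B_8)}$, and $H$ is locally compact. As $H=\pi(\Gamma)O$, the group $H$ is compactly generated and preimages of compact sets are $\ell$-bounded. In particular, $H$ is not compact.

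Define a pseudo-length on $H$ by $\ell_H(h)=\inf\{r\mid h\in\overline{\pi(B_r)}\}$. If $h\in\pi(g)O$, then $|\ell_H(h)-\ell(g)|\le8$. By Lemma \ref{Lem:basic}(b), each shell of width $t$ in $H$ lies in a single set $QhQ$, where $Q=\overline{\pi(B_{t+25})}$. So $H$ has few directions.
\end{proof}

\paragraph{5.2. Excluding negative curvature.}
We use the following two theorems. A \emph{$K$-approximate subgroup} is a symmetric set $A\ni1$ such that $AA\subseteq XA$ for some symmetric set $X$ with $|X|\le K$.

\begin{thm}[{Breuillard--Green--Tao \cite[Theorem 1.6]{BGT}}]\label{Thm:BGT}
Let $A$ be a finite $K$-approximate subgroup of a group. Then there are subgroups $E\lhd L$ such that $E\subseteq A^4$, the group $L/E$ is nilpotent of class at most $c(K)$, and $A$ is covered by at most $c(K)$ left cosets of $L$. Here $c(K)$ depends only on $K$.
\end{thm}

\begin{thm}[van Bon--Stellmacher \cite{vBS}]\label{Thm:vBS}
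Let a group act on a finite connected graph with all valencies at least $3$. Suppose that the stabilizer of each vertex is transitive on the non-backtracking paths of length $s$ that start at this vertex. Then $s\le9$.
\end{thm}

\begin{prop}\label{Prop:flat}
The ultralimit of an admissible sequence is quasi-isometric to a Euclidean space.
\end{prop}

\begin{proof}
We keep the notation of the proof of Lemma \ref{Lem:model}. By Theorem \ref{Thm:LC}, $H$ has a continuous, proper, cocompact, standard action on an unbounded model space $M$. The group $\Gamma$ acts coboundedly on $S_\omega$ and on $M$, and the two actions have the same bounded subsets of $\Gamma$. By the Svarc--Milnor argument, $S_\omega$ is quasi-isometric to $M$. There are two cases to exclude.

\emph{Case 1: $M$ is a negatively curved symmetric space.} The kernel of the action of $\Gamma$ on $M$ lies in some $B_c$. For $g\in G_i$, let $\|g\|=\max_x\d_{S_i}(x,gx)$. This function is continuous and invariant under conjugation.

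We claim that $\|\cdot\|\le c+3$ on $G_i^\circ$ for $\omega$-almost all $i$. Otherwise, connectedness gives elements $g_i$ with $\|g_i\|=c+3$. After conjugating, we may assume that $\ell_i(g_i)\ge c+1$. The element $g=(g_i)$ has a bounded conjugacy class in $\Gamma$, so it moves all points of $M$ by a bounded amount. Such an isometry of $M$ is trivial. This contradicts $\ell(g)>c$ and proves the claim.

The group $G_i^\circ$ is the intersection of the open normal subgroups of $G_i$. By compactness, one of these subgroups, say $W_i$, lies in $B_{i,c+4}$. Apply Theorem \ref{Thm:BGT} to the image of $B_{i,9}$ in the finite group $G_i/W_i$, with $K=2N^{18}$. Pull the resulting subgroups back to $G_i$, form their ultraproducts, and intersect these with $\Gamma$. We obtain subgroups $E\lhd L\le\Gamma$ such that $E$ is bounded, $L/E$ is nilpotent, and $B_8$ is covered by finitely many cosets of $L$.

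The subgroup $\overline{\pi(L)}$ has non-empty interior, so it is open in $H$. Its image in $\Isom(M)$ therefore contains the identity component $I$ of the image of $H$, and $I$ is $0$-isotropic. The fixed set of $E$ in $M$ is non-empty, closed and $L$-invariant, so it is all of $M$. Thus $I$ is nilpotent. This is impossible, since the action of $I$ is of general type and so $I$ contains a non-abelian free group.

\emph{Case 2: $M$ is a thick tree.} Let $v,v'$ be adjacent vertices, with stabilizers $V,V'$ in $\Gamma$. Since $\pi(\Gamma)$ is dense and vertex stabilizers in $H$ are open, the action of $\Gamma$ on $M$ is standard.

We first show that $V$ is an ultraproduct of subgroups of finite index. As $H_v$ is open, there are $z_1=1,z_2,\dots,z_s\in\Gamma$ and $0<\theta\le N^{-2}$ such that $V$ contains every $g\in\Gamma$ with
$$\beta(g)=\max_j\delta(gz_j,z_j)<\theta.$$
As $H_v$ is compact, there is a finite set $X\subseteq V$ with $V=X\{\beta<\theta/3\}$. Choose representing sequences for the $z_j$ and the elements of $X$. They define continuous functions $\beta_i$ on $G_i$ and finite sets $X_i\subseteq G_i$. The ultraproduct of the open sets $V_i=X_i\{\beta_i<\theta/2\}$ lies in $\Gamma$, because $\theta\le N^{-2}$. It both contains $V$ and is contained in $V$. By \L o\'s's theorem, $V_i$ is a subgroup for $\omega$-almost all $i$. Being open, it has finite index. We define $V_i'$ in the same way.

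Consider the finite bipartite graph with vertex set $G_i/V_i\sqcup G_i/V_i'$ and edge set $G_i/(V_i\cap V_i')$. Let $Y_i$ be its component containing the base edge. The same construction applied to $V$ and $V'$ gives the tree $M$, since $\langle V,V'\rangle$ acts on $M$ with an edge as a strict fundamental domain.

In $M$, the two base vertices have valency at least $3$, and their stabilizers are transitive on the non-backtracking paths of length $10$ that start at them. These are first order statements about a group with two distinguished subgroups. Hence they hold for $Y_i$ for $\omega$-almost all $i$. Every vertex of $Y_i$ is a translate of a base vertex under $\langle V_i,V_i'\rangle$, so this contradicts Theorem \ref{Thm:vBS}.
\end{proof}

\paragraph{5.3. The first non-Euclidean scale.}
We now follow the spaces $S_i$ up to the scale at which they stop looking flat. It turns out to be comparable to the diameter.

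\begin{lem}\label{Lem:scale}
Let $(S_i)$ be admissible. After passing to a subsequence, there are $t_i\to\infty$ such that $t_i^{-1}S_i$ converges in the Gromov--Hausdorff metric to a compact model space $M$ other than a point.
\end{lem}

\begin{proof}
By Proposition \ref{Prop:flat}, $S_\omega$ is quasi-isometric to some $\EE^n$, $n\ge1$. Its asymptotic cones are geodesic, $0$-isotropic, and bi-Lipschitz equivalent to $\EE^n$. By Theorem \ref{Thm:WT}, they are isometric to $\EE^n$. Hence the rescaled balls of large radius about the base point of $S_\omega$ converge to the Euclidean unit ball $\mathbb B^n$.

Choose $0<\eta<1/100$ different from all the numbers $\d_{GH}(\mathbb B^k,\mathbb B^n)$, $k\ge0$. Let $e_i(r)$ be the Gromov--Hausdorff distance from $\mathbb B^n$ to the unit ball about $o_i$ in $r^{-1}S_i$. Since the spaces are geodesic, these functions are equicontinuous on $[1,\infty)$. For fixed $r$, the $r$-balls in $S_i$ have $2$-nets of bounded size. So for $\omega$-almost all $i$, they are within an absolute constant of the $r$-ball in $S_\omega$. Consequently, there is $r_0\ge2$ such that $\lim_\omega e_i(r)<\eta/2$ for all $r\ge r_0$.

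For fixed $i$, we have $e_i(r)\to1$ as $r\to\infty$. Thus, for $\omega$-almost all $i$, there is a least $t_i>r_0$ with $e_i(t_i)=\eta$. By equicontinuity, $\lim_\omega t_i=\infty$.

Let $r_0\le r\le t_i$. Every ball of radius $r/2$ in $S_i$ can be moved by an isometry into the $r$-ball about $o_i$. As $e_i(r)\le\eta$, it is covered by $N_1$ balls of radius $r/4$, where $N_1$ depends only on $n$. It follows that the spaces $(t_i^{-1}S_i,o_i)$ converge along $\omega$, in the pointed Gromov--Hausdorff sense, to a proper geodesic space $M$. This space is $0$-isotropic, so it is listed in Theorem \ref{Thm:WT}. Its unit ball is at distance exactly $\eta$ from $\mathbb B^n$. Hence $M$ is neither a point nor a Euclidean space.

If $M$ were non-compact, it would be a negatively curved symmetric space. It would also be the ultralimit of the admissible sequence $(t_i^{-1}S_i)$, contrary to Proposition \ref{Prop:flat}. So $M$ is compact. Since the spaces are geodesic, pointed convergence to $M$ implies convergence in the Gromov--Hausdorff metric.
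\end{proof}

\paragraph{5.4. Constructing the action.}
We need two more facts about compact Lie groups.
\begin{enumerate}
\item[({\bf C}$_1$)] (Montgomery--Zippin \cite{MZ42}.) If closed subgroups $J_i$ of a compact Lie group converge to $J$ in the Hausdorff metric, there are $x_i\to1$ such that $x_iJ_ix_i^{-1}\le J$ for all large $i$.
\item[({\bf C}$_2$)] (See Field \cite{Fie}.) In a compact connected semisimple Lie group, the set of pairs that generate a dense subgroup is open and non-empty.
\end{enumerate}

\begin{lem}\label{Lem:action}
In the setting of Lemma \ref{Lem:scale}, after passing to a further subsequence, each $G_i$ has a continuous standard action on $t_iM$ that satisfies condition (ii) of Proposition \ref{Prop:add}.
\end{lem}

\begin{proof}
Below, $o(1)$ denotes quantities that tend to $0$ as $i\to\infty$, uniformly in all other variables. Choose maps $F_i\colon t_i^{-1}S_i\to M$ with distortion $o(1)$ and $o(1)$-dense images. By the Arzel\`a--Ascoli theorem, for each $g\in G_i$ there is $\psi_i(g)\in\Isom(M)$ such that
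\begin{equation}\label{Eq:psi}
\d_M\big(F_i(gx),\psi_i(g)F_i(x)\big)=o(1)\qquad\forall\,x\in S_i.
\end{equation}
We can take $\psi_i$ to be constant on the pieces of a fine finite Borel partition of $G_i$. Embed $\Isom(M)$ in an orthogonal group $O(d)$. Then (\ref{Eq:psi}) gives $\|\psi_i(gh)-\psi_i(g)\psi_i(h)\|=o(1)$.

We correct $\psi_i$ to a homomorphism, as in Kazhdan's theorem \cite{Kaz}. Give $G_i$ its Haar probability measure, and let $\Lambda$ be the left regular representation on $L^2(G_i,\RR^d)$. The formula $(Tv)(x)=\psi_i(x^{-1})v$ defines an isometric embedding $T$ of $\RR^d$ in this space, and $\|\Lambda(g)T-T\psi_i(g)\|=o(1)$. Hence the average of the projections $\Lambda(g)TT^*\Lambda(g)^{-1}$ is $o(1)$-close to $TT^*$. So is its spectral projection $\Pi$ for the interval $[1/2,1]$, and $\Pi$ commutes with $\Lambda$. The isometric factor $T'$ in the polar decomposition of $\Pi T$ maps $\RR^d$ onto the range of $\Pi$ and is $o(1)$-close to $T$. Therefore $\rho_i(g)=T'^*\Lambda(g)T'$ is a continuous homomorphism $G_i\to O(d)$ with $\|\rho_i-\psi_i\|=o(1)$.

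Passing to a subsequence, assume that the groups $\rho_i(G_i)$ converge to a closed subgroup $J\le\Isom(M)$. By (\ref{Eq:psi}), $J$ is $0$-isotropic on $M$. By ({\bf C}$_1$), we may conjugate $\rho_i$ by elements tending to $1$ so that $\rho_i(G_i)\le J$. Then $G_i$ acts on $M$, and (\ref{Eq:psi}) holds with $\rho_i$ in place of $\psi_i$. For large $i$, this gives condition (ii) with $p_0=F_i(o_i)$.

It remains to check that the action is standard when $\dim M\ge2$. A central element of the Lie algebra of $J$ defines a $J^\circ$-invariant vector field on $M$. This field vanishes, since point stabilizers in $J^\circ$ are transitive on the unit tangent spheres. So $J^\circ$ is semisimple. By ({\bf C}$_2$), the closed group $\rho_i(G_i)$ contains $J^\circ$ for large $i$. It is therefore $0$-isotropic.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:dir}]
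We may assume that $G$ is a closed subgroup of $\Isom(S)$. Then $G$ is locally compact, compactly generated and non-compact. Fix $o\in S$, and let $\ell(g)=\d_S(o,go)$ and $B_r=\{\ell\le r\}$. Choose $k$ so that $\mathcal R=\{r\mid\nu_D(r)\le k\}$ is unbounded.

Let $r\in\mathcal R$. For each $g$ with $r\le\ell(g)\le r+t$, choose $y_g\in[o,go]$ at distance $r$ from $o$. Divide these elements into $k$ classes, according to the pair near which $(o,y_g)$ can be moved. If $g$ and $h$ are in the same class, some $u\in B_{2D}$ satisfies $\d_S(uy_g,y_h)\le2D$. Hence $h\in B_{2D}\,g\,B_{2D+2t}$. Thus $G$ has few directions. Theorem \ref{Thm:LC} provides the action on $M$, and the Svarc--Milnor lemma provides the quasi-isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
After rescaling, we may assume that $D=1$. If $S$ is unbounded, $\Isom(S)$ has few directions by the previous proof. Part (a) follows from Theorem \ref{Thm:LC} and case (i) of Proposition \ref{Prop:add}.

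Suppose that (b) fails for some $N$. Then for each $i$ there is a compact, geodesic, $1$-isotropic space $S_i$ that satisfies the covering condition and has no $i$-rough conjugacy to a standard action on a model space. Since a point is a model space, $\diam S_i>i$. So $(S_i)$ is admissible. By Lemmas \ref{Lem:scale} and \ref{Lem:action} and case (ii) of Proposition \ref{Prop:add}, infinitely many $S_i$ have a $6000$-rough conjugacy of the required kind. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Cor:dich} and \ref{Cor:graphs}]
All model spaces other than $\EE^n$, $n\ge2$, are hyperbolic. So Corollary \ref{Cor:dich} follows from Theorem \ref{Thm:main}.

In Corollary \ref{Cor:graphs}(a), let $G=\operatorname{Aut}(X)$ and $\ell(g)=\d(v,gv)$. For each of the given radii $r$, the shell $\{r\le\ell\le r+t\}$ is covered by $k$ sets of the form $G_v\,g\,B_t$. So $G$ has few directions. It is totally disconnected, and Section 3.3 shows that it is quasi-isometric to a tree. Hence so is $X$.

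In Corollary \ref{Cor:graphs}(b), the covering number $N$ is bounded in terms of $k$ and $D$, so Theorem \ref{Thm:main}(b) applies. If the graph is a cycle, there is nothing to prove. Otherwise its isometry group is finite. A finite group has no standard action on a manifold of dimension at least $2$. Therefore the model space is a point or a circle.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BW} U. Baumgartner, G. Willis, Contraction groups and scales of automorphisms of totally disconnected locally compact groups, \emph{Israel J. Math.} 142 (2004).
\bibitem{Ben} I. Benjamini, The uniform Gromov Hausdorff gap problem for approximating spheres by finite homogeneous spaces, arXiv:2608.01156.
\bibitem{vBS} J. van Bon, B. Stellmacher, Locally $s$-transitive graphs, \emph{J. Algebra} 441 (2015).
\bibitem{BF} E. Breuillard, K. Fujiwara, On the joint spectral radius for isometries of non-positively curved spaces and uniform growth, \emph{Ann. Inst. Fourier} 71 (2021).
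\bibitem{BGT} E. Breuillard, B. Green, T. Tao, The structure of approximate groups, \emph{Publ. Math. IH\'ES} 116 (2012).
\bibitem{BM} M. Burger, S. Mozes, Groups acting on trees: from local to global structure, \emph{Publ. Math. IH\'ES} 92 (2000).
\bibitem{Cam} P. Cameron, There are only finitely many finite distance-transitive graphs of given valency greater than two, \emph{Combinatorica} 2 (1982).
\bibitem{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod, R. Tessera, Amenable hyperbolic groups, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{CS} E. Croot, O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{Fie} M. Field, Generating sets for compact semisimple Lie groups, \emph{Proc. Amer. Math. Soc.} 127 (1999).
\bibitem{Gel} T. Gelander, Limits of finite homogeneous metric spaces, \emph{Enseign. Math.} 59 (2013).
\bibitem{Ham} U. Hamenst\"adt, Isometry groups of proper hyperbolic spaces, \emph{Geom. Funct. Anal.} 19 (2009).
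\bibitem{Hru} E. Hrushovski, Stable group theory and approximate subgroups, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{Kaz} D. Kazhdan, On $\varepsilon$-representations, \emph{Israel J. Math.} 43 (1982).
\bibitem{KM} B. Kr\"on, R. M\"oller, Analogues of Cayley graphs for topological groups, \emph{Math. Z.} 258 (2008).
\bibitem{LP} N. Lebedeva, A. Petrunin, Metric foundations of geometry, arXiv:2609.26410.
\bibitem{Mac} H. D. Macpherson, Infinite distance transitive graphs of finite valency, \emph{Combinatorica} 2 (1982).
\bibitem{MZ42} D. Montgomery, L. Zippin, A theorem on Lie groups, \emph{Bull. Amer. Math. Soc.} 48 (1942).
\bibitem{MZ55} D. Montgomery, L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{OO} D. Osin, K. Oyakawa, Classifying group actions on hyperbolic spaces (with an appendix by D. Osin and A. Rapinchuk), arXiv:2504.21203.
\bibitem{Tit} J. Tits, Sur certaines classes d'espaces homog\`enes de groupes de Lie, \emph{Acad. Roy. Belg. Cl. Sci. M\'em.} 29 (1955).
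\bibitem{TY} M. Tointon, A. Yadin, Horofunctions on graphs of linear growth, \emph{C. R. Math. Acad. Sci. Paris} 354 (2016).
\bibitem{Wan} H.-C. Wang, Two-point homogeneous spaces, \emph{Ann. of Math.} 55 (1952).
\bibitem{Wil} G. Willis, The structure of totally disconnected, locally compact groups, \emph{Math. Ann.} 300 (1994).
\end{thebibliography}

\end{document}
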